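\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\rd}{\,\mathrm d}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\title[Multilinear singular integrals without quadratic resonance]
{Multilinear singular integrals without quadratic resonance lose at most an iterated logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a smooth Calder\'on--Zygmund kernel on $\R^m$ and let $a_1,\dots,a_n\in\mathbb Q^m$. If the quadratic forms $x^2$ and $(x-a_i\cdot t)^2$ are linearly independent, we prove that
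\[
 \int_{r\le|t|\le R}f_1(x-a_1\cdot t)\cdots f_n(x-a_n\cdot t)\,K(t)\rd t
\]
has norm $O((\log\log(R/r))^C)$ in the local $L^2$ range and $O((\log(R/r))^\varepsilon)$ in the whole Banach range. This allows $n$ to be as large as $m(m+3)/2$, whereas the theorem of Muscalu, Tao, and Thiele stops at $n=2m$. For the multilinear Hilbert transforms of every order, we obtain bounds independent of the truncation on bounded periodic functions with Fourier coefficients in $\ell^q$, for any $q<2$.
\end{abstract}

\subjclass[2020]{42B20}
\keywords{multilinear Hilbert transform, true complexity, variation norm}
\maketitle

\section{Introduction and main results}

Given distinct nonzero vectors $a_1,\dots,a_n\in\R^m$ and a kernel $K$ on $\R^m$, we study the operator
\begin{equation}\label{eq:def}
 T_K(f_1,\dots,f_n)(x)=\int_{\R^m}\prod_{i=1}^nf_i(x-a_i\cdot t)\,K(t)\rd t,\qquad x\in\R .
\end{equation}
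For $m=1$ and $K=\text{p.v.}\,1/t$, this is the $n$-linear Hilbert transform. For Calder\'on--Zygmund kernels, it is expected to map $L^{p_1}\times\dots\times L^{p_n}$ to $L^p$ whenever
\begin{equation}\label{eq:range}
 1<p_1,\dots,p_n\le\infty,\qquad \frac1p=\sum_{i=1}^n\frac1{p_i},\qquad 1\le p<\infty .
\end{equation}

Lacey and Thiele~\cite{LT1,LT2} proved this for the bilinear Hilbert transform. Their method estimates wave packet coefficients in absolute value, and it meets two barriers. One is the exponent $p=2/3$. At the far end of the range beyond it, Alves and Grafakos~\cite{AG} recently disproved the restricted weak type $(1,1,1/2)$. The other barrier, which is our subject, is the number of functions. Muscalu, Tao, and Thiele~\cite{MTT} proved bounds for~\eqref{eq:def} when the vectors are in general position and
\begin{equation}\label{eq:MTT}
 n\le 2m .
\end{equation}
This says that the singularity of the multiplier has dimension less than $(n+1)/2$; see also~\cite{DPT,DTT}. The first case beyond~\eqref{eq:MTT}, the trilinear Hilbert transform with slopes $1,2,3$, was recently treated by OpenAI~\cite{OAI} and, for further exponents, by Hu~\cite{Hu}. For the Hilbert transforms of higher order truncated to $N$ scales, the trivial bound $O(N)$ was improved to $o(N)$ by Tao~\cite{Tao} and Zorin-Kranich~\cite{ZK}. Durcik, Kova\v c, and Thiele~\cite{DKT} obtained $O(N^{1-\delta})$, with $\delta$ exponentially small in $n$.

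We reduce the loss to a power of $\log N$ for a class of operators in which $n$ may grow quadratically with $m$. A \emph{piece at scale $r$} is a function $r^{-m}\psi(t/r)$, where $\psi$ is real, is supported in $\{1/2\le|t|\le2\}$, has integral zero, and satisfies $\|\psi\|_{C^{2m+2}}\le1$. A \emph{kernel with $N$ scales} is a sum of at most $N$ pieces at distinct scales in $2^{\Z}$. The scales need not be consecutive. We call a list of vectors $\alpha_0,\dots,\alpha_d$ \emph{square-independent} if the quadratic forms $(x-\alpha_i\cdot t)^2$ on $\R^{1+m}$ are linearly independent.

\begin{theorem}\label{thm:main}
Let $a_1,\dots,a_n\in\mathbb Q^m$ and suppose that $0,a_1,\dots,a_n$ is square-independent. For all exponents as in~\eqref{eq:range}, every $\varepsilon>0$, and every kernel $K$ with $N\ge2$ scales,
\begin{equation}\label{eq:main}
 \|T_K(f_1,\dots,f_n)\|_p\le C_\varepsilon N^\varepsilon\prod_{i=1}^n\|f_i\|_{p_i}.
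\end{equation}
If $p_1,\dots,p_n\ge2\ge p$, then $C_\varepsilon N^\varepsilon$ may be replaced by $C(\log N)^C$. The constants do not depend on $K$ or $N$.
\end{theorem}

The hypothesis says precisely that the associated $(n+1)$-linear form has no symmetry under quadratic modulations $f_i(y)\mapsto e^{2\pi\mathrm ic_iy^2}f_i(y)$. It holds outside a proper algebraic set of vectors whenever
\[
 n\le m(m+3)/2 .
\]
To our knowledge, no subpolynomial bound was available for vectors in general position with $m\ge2$ and $n>2m$.

A smooth homogeneous kernel with mean zero, truncated to $r\le|t|\le R$, is a multiple of a kernel with $O(\log(R/r))$ scales, plus a function with bounded $L^1$ norm. This gives the bounds in the abstract. Since the scales and the signs of the pieces are arbitrary, we also get a statement without truncation.

\begin{corollary}
Under the hypotheses of Theorem~\ref{thm:main}, let $K_k$ be a piece at scale $2^k$ for each $k\in\Z$. Then, for every $q>1$,
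\[
 \bigg(\sum_{k\in\Z}\Big|\int f_0\,T_{K_k}(f_1,\dots,f_n)\Big|^q\bigg)^{1/q}
 \le C_q\|f_0\|_{p'}\prod_{i=1}^n\|f_i\|_{p_i}.
\]
\end{corollary}

Indeed, for normalized functions the $N$ largest of these integrals have total modulus $O(N^\varepsilon)$.

The Hilbert transforms of order $n\ge3$ do have quadratic symmetries. For them, our argument gives bounds independent of the truncation as soon as the inputs satisfy slightly more than Bessel's inequality. Write $\T=\R/\Z$.

\begin{theorem}\label{thm:periodic}
Let $a_1,\dots,a_n\in\R^m$ be arbitrary, and let $1\le q<2$, $1\le p<\infty$, and $B\ge2$. If $f_1,\dots,f_n$ are functions on $\T$ with $\|f_i\|_\infty\le1$ and $\|\wh f_i\|_{\ell^q}\le B$, then
\[
 \|T_K(f_1,\dots,f_n)\|_{L^p(\T)}\le C(\log B)^C
\]
for every kernel $K$ with finitely many scales. The constant depends only on $m,n,p,q$.
\end{theorem}

For $q=2$, the condition on the coefficients is automatic, and the statement would be the multilinear Hilbert transform conjecture for bounded periodic functions.

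Both proofs start by writing the integrand in~\eqref{eq:def} as a product of translations and multiplication operators applied to a vector in $L^2$. We measure this vector-valued function of $t$ by a quadratic variation norm of its spectrum. Multiplication by a bounded function costs nothing in this norm, and a translation costs a power of the logarithm of the number of frequencies. For Theorem~\ref{thm:main}, square independence lets us insert projections that retain only $N^C$ frequencies on each interval. These projections change with the scale, but the errors caused by the changes are products of two square summable factors.

The logarithmic estimate is of Rademacher--Menshov type. It is related to the bound for triangular truncation~\cite{KP} and to Bourgain's multi-frequency lemma~\cite{Bou}. Square independence is the condition of true complexity one of Gowers and Wolf~\cite{GW}. The one deep result that we quote is the single-scale inequality of Manners~\cite{Man}, stated as Theorem~\ref{thm:Manners}. We apply it through a Hahn--Banach argument of the kind surveyed in~\cite{Gow}.

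We expect~\eqref{eq:main} to hold with no dependence on $N$, but we do not prove this. Nor do we settle the multilinear Hilbert transform conjecture or treat $p<1$.

Section~\ref{sec:V} develops the variation norm and proves Theorem~\ref{thm:periodic}. Section~\ref{sec:single} contains the estimates at one scale. The projections are constructed in Section~\ref{sec:proj}, and the projected operators are summed in Section~\ref{sec:sum}. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:proof}.

We write $e(s)=e^{2\pi\mathrm is}$ and $\tau^sg(y)=g(y-s)$. Positive constants $C,c$, and those implicit in $\lesssim$, may change from line to line. They never depend on the kernel or the number of scales. The notation $X\lessapprox Y$ means $X\le C(\log N)^CY$.

\section{A variation norm for trigonometric polynomials}\label{sec:V}

In this section we define the norm used in both proofs and establish its properties. Fix a kernel $K$ with finitely many scales and put $\mu(\zeta)=\int K(t)e(\zeta\cdot t)\rd t$. For a frequency $\zeta$, the symbol $|\zeta|$ denotes the maximum norm. Summing over the pieces in the usual way gives
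\begin{equation}\label{eq:symbol}
 \mu(0)=0,\qquad \mu(-\zeta)=\overline{\mu(\zeta)},\qquad
 |\partial^\gamma\mu(\zeta)|\lesssim|\zeta|^{-|\gamma|}\quad\text{for }|\gamma|\le2m+1 .
\end{equation}

\subsection{Definition}
A \emph{box} is a product of intervals, which may be degenerate or unbounded and may or may not contain their endpoints. Let $\Theta$ consist of the constant function $1$ and all translates $\mu(\cdot-\xi)$.

Let $H$ be a Hilbert space. A \emph{polynomial} is a finite sum $u(t)=\sum_\zeta u_\zeta e(\zeta\cdot t)$ with $\zeta\in\R^m$ and $u_\zeta\in H$. Put $u[\phi]=\sum_\zeta\phi(\zeta)u_\zeta$ and
\[
 \|u\|_V^2=\sup\sum_\beta\big\|u[\theta_\beta\chi_{R_\beta}]\big\|^2 .
\]
The supremum is over finite families of disjoint boxes $R_\beta$ and over $\theta_\beta\in\Theta$.

This norm is unchanged when $u$ is multiplied by $e(\xi\cdot t)$. We have $\|u[\mu]\|\le\|u\|_V$, and $\|Au\|_V\le\|A\|\,\|u\|_V$ for any operator $A$ on $H$. A constant polynomial $g$ satisfies $\|g\|_V\lesssim\|g\|$.

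Let $u_S$ be the part of $u$ with frequencies in $S$. If the sets $S_\beta$ are disjoint and each is a union of at most $m$ disjoint boxes, then
\begin{equation}\label{eq:disjoint}
 \sum_\beta\|u_{S_\beta}\|_V^2\le m\|u\|_V^2 .
\end{equation}
The intersection of a shell $\{\rho<|\zeta|\le\rho'\}$ with a closed orthant is such a union.

\begin{lemma}\label{lem:BV}
Let $R\subseteq\R^d$ be a box with sides at most $\rho_1,\dots,\rho_d$. Let $\phi$ be smooth, with $|\partial^\gamma\phi|\le\prod_i\rho_i^{-\gamma_i}$ on $R$ for all $\gamma\in\{0,1\}^d$. Then $\phi\chi_R=\int\chi_{R'}\rd\nu(R')$ for a measure $\nu$ on boxes $R'\subseteq R$ with total variation at most $2^d$.
\end{lemma}

\begin{proof}
In each variable, apply the identity $\phi(z)=\phi(z_0)+\int_{z_0}^{z_1}\phi'(s)\chi_{\{s<z\}}\rd s$, where $z_0,z_1$ are the endpoints of the corresponding side.
\end{proof}

\subsection{Orthogonal decompositions}

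\begin{lemma}\label{lem:RM}
Let $u$ have at most $W\ge2$ frequencies. If the operators $A_\beta$ satisfy $\sum_\beta\|A_\beta g\|^2\le\|g\|^2$ for all $g\in H$, then
\[
 \sum_\beta\|A_\beta u\|_V^2\lesssim(\log W)^C\|u\|_V^2 .
\]
\end{lemma}

\begin{proof}
Let $Z$ be the set of frequencies. For each coordinate, list the distinct values that it takes on $Z$ in increasing order, and divide the list into dyadic blocks. There are $O(\log W)$ generations of blocks. Call a box \emph{canonical} if each of its sides is the convex hull of a block. For every box $R$, the function $\chi_R$ agrees on $Z$ with a sum of $O((\log W)^m)$ indicators of canonical boxes contained in $R$.

Let $\mathcal F$ be the family of pairs $(\theta,R')$ in which $R'$ is canonical and $\theta$ is either $1$ or $\mu(\cdot-\xi')$, where $\xi'$ is a corner of a canonical box containing $R'$. For polynomials $v$ with frequencies in $Z$, set
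\[
 [v]^2=\sum_{(\theta,R')\in\mathcal F}\|v[\theta\chi_{R'}]\|^2 .
\]
The canonical boxes form $O((\log W)^m)$ disjoint families, and each box occurs in $O((\log W)^m)$ pairs. Hence $[v]\lesssim(\log W)^C\|v\|_V$. Also $\sum_\beta[A_\beta u]^2\le[u]^2$. It remains to prove that $\|v\|_V\lesssim(\log W)^C[v]$.

We claim that, for every box $R$ and $\theta\in\Theta$,
\begin{equation}\label{eq:canonical}
 \|v[\theta\chi_R]\|\lesssim(\log W)^C
 \max_{(\theta',R')\in\mathcal F,\ R'\subseteq R}\|v[\theta'\chi_{R'}]\| .
\end{equation}
This suffices, because disjoint boxes $R$ lead to different members of $\mathcal F$.

The claim is clear for $\theta=1$. Let $\theta=\mu(\cdot-\xi)$. After splitting $R$, we may assume that it is canonical and lies in a closed orthant with vertex $\xi$. Let $\xi'$ be its corner nearest to $\xi$ in each coordinate, and put $\rho=|\xi'-\xi|$. We may assume $\rho>0$. For $\zeta\in R$, the vectors $\zeta-\xi'$ and $\xi'-\xi$ lie in the same closed orthant. Thus $|\zeta-\xi|\ge\rho$, and every point of the segment from $\zeta-\xi'$ to $\zeta-\xi$ has norm at least $|\zeta-\xi'|$.

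Let $R_0=R\cap\{|\zeta-\xi'|\le\rho\}$ and $R_i=R\cap\{2^{i-1}\rho<|\zeta-\xi'|\le2^i\rho\}$ for $i\ge1$. Then
\[
 \theta\chi_R=\mu(\cdot-\xi')(\chi_R-\chi_{R_0})+\theta\chi_{R_0}
 +\sum_{i\ge1}\big(\mu(\cdot-\xi)-\mu(\cdot-\xi')\big)\chi_{R_i}.
\]
The first term is handled by splitting $R_0$ into canonical boxes. By~\eqref{eq:symbol} and Lemma~\ref{lem:BV}, the second is a superposition of indicators of subboxes of $R$ with total mass $O(1)$. By the mean value theorem, so is the $i$th term of the sum, with total mass $O(2^{-i})$. The case $\theta=1$ now gives~\eqref{eq:canonical}.
\end{proof}

\begin{corollary}\label{cor:shear}
Let $U(t)=\sum_\beta e(\xi_\beta\cdot t)P_\beta$, where the $P_\beta$ are finitely many mutually orthogonal projections. If $u$ has at most $W\ge2$ frequencies, then $\|Uu\|_V\lesssim(\log W)^C\|u\|_V$.
\end{corollary}

\begin{proof}
The polynomials $e(\xi_\beta\cdot t)P_\beta u(t)$ take values in orthogonal subspaces. Therefore $\|Uu\|_V^2\le\sum_\beta\|P_\beta u\|_V^2$, and Lemma~\ref{lem:RM} applies.
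\end{proof}

\subsection{Integral estimates}

\begin{lemma}\label{lem:pair}
If $u,v$ have at most $W\ge2$ frequencies and $r>0$, then
\begin{align}
 r^{-m}\int_{|t|\le2r}\|u(t)\|^2\rd t&\lesssim\|u\|_V^2,\label{eq:local}\\
 \Big|\int\langle u(t),v(t)\rangle K(t)\rd t\Big|&\lesssim(\log W)^C\|u\|_V\|v\|_V.\label{eq:pair}
\end{align}
\end{lemma}

\begin{proof}
Choose $\varphi$ with $|\varphi(t)|\ge1$ for $|t|\le2$ and $\wh\varphi\in C_c^\infty((-\frac12,\frac12)^m)$. By Plancherel's theorem, the left side of~\eqref{eq:local} is at most
\[
 \int_{[0,1)^m}\sum_{\nu\in\Z^m}\big\|u[\wh\varphi(\xi+\nu-r\,\cdot)]\big\|^2\rd\xi .
\]
For fixed $\xi$, these symbols are supported in disjoint cubes of side $1/r$. Lemma~\ref{lem:BV} gives~\eqref{eq:local}.

The integral in~\eqref{eq:pair} equals $\sum_{\zeta,\zeta'}\mu(\zeta-\zeta')\langle u_\zeta,v_{\zeta'}\rangle$. Form canonical boxes from the union of the two sets of frequencies. Two values of a coordinate either coincide or lie in the two halves of a unique block. This partitions the pairs $(\zeta,\zeta')$ into products $R\times R'$ of canonical boxes. The products fall into $O((\log W)^m)$ families, in each of which the boxes $R$ are disjoint and the boxes $R'$ are disjoint. By~\eqref{eq:disjoint} and the Cauchy--Schwarz inequality, it suffices to treat one product, so we assume $u=u_R$ and $v=v_{R'}$.

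The terms with $\zeta=\zeta'$ vanish. For any other product, a common modulation of $u$ and $v$ places $R$ and $-R'$ in the same closed orthant, with neither containing the origin. Then $|\zeta-s\zeta'|\ge|\zeta|$ and $|s\zeta-\zeta'|\ge|\zeta'|$ for $0\le s\le1$. Let $S_i=\{2^{i-1}<|\zeta|\le2^i\}$. For $\zeta\in R\cap S_i$ and $\zeta'\in R'\cap S_j$, write
\[
 \mu(\zeta-\zeta')=\mu(\zeta)\chi_{\{j\le i\}}+\overline{\mu(\zeta')}\chi_{\{j>i\}}+E_{ij}(\zeta,\zeta').
\]
By~\eqref{eq:symbol}, for $\gamma,\gamma'\in\{0,1\}^m$ we have
\[
 |\partial_\zeta^\gamma\partial_{\zeta'}^{\gamma'}E_{ij}|\lesssim2^{-|i-j|}\,2^{-i|\gamma|-j|\gamma'|}.
\]
Lemma~\ref{lem:BV} in $2m$ variables bounds the contribution of $E_{ij}$ by $C2^{-|i-j|}\|u_{S_i}\|_V\|v_{S_j}\|_V$. By~\eqref{eq:disjoint}, these bounds sum to $O(\|u\|_V\|v\|_V)$.

The first main term contributes $\sum_{j\le i}\langle u_{S_i}[\mu],v_{S_j}[1]\rangle$. At most $2W$ shells are occupied. Divide the list of their indices into dyadic blocks. As above, the relation $j\le i$ splits into $O(\log W)$ families of products of blocks, with disjoint factors within each family. Consecutive shells form a shell, so~\eqref{eq:disjoint} bounds each family by $C\|u\|_V\|v\|_V$. The second main term is symmetric to the first.
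\end{proof}

\subsection{Periodic functions}

\begin{proof}[Proof of Theorem~\ref{thm:periodic}]
Let $H=L^2(\T)$. Say that a polynomial $u$ has \emph{size at most $W$} if $u(t)(y)$ is a combination of at most $W$ functions $e(\eta y+\zeta\cdot t)$ with $\eta\in\Z$. Consider the three operations
\[
 u(t)\mapsto\tau^{b\cdot t}u(t),\qquad
 u(t)\mapsto\int u(t')K(t')\rd t',\qquad
 u(t)\mapsto f_i\,u(t).
\]
Each is linear and continuous on bounded continuous $H$-valued functions. Let $L$ be a composition of such operations, followed by evaluation at $t=0$. We prove by induction on the number of operations that
\begin{equation}\label{eq:word}
 \|Lu\|_2\lesssim(\log W)^C\|u\|_V\qquad\text{if $u$ has size at most $W$ and $W\ge B$.}
\end{equation}

With no operations, $Lu=u[1]$ and this is clear. Otherwise, consider the operation applied first. The first two types do not increase the size. They multiply the norm by at most $C(\log W)^C$, by Corollary~\ref{cor:shear} and the bound for $u[\mu]$.

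Now consider multiplication by $f=f_i$. At most $(B/\lambda)^q$ Fourier coefficients of $f$ exceed $\lambda$ in modulus, and the squares of the others sum to at most $B^q\lambda^{2-q}$. So for each integer $s\ge0$ there is a trigonometric polynomial $f^{(s)}$ with at most $W^{C2^s}$ terms and $\|f-f^{(s)}\|_2\le W^{-2^s}$.

Each $u[\phi]$ has at most $W$ Fourier coefficients, so $\|u[\phi]\|_\infty\le W^{1/2}\|u[\phi]\|_2$. It follows that $\|gu\|_V\le W^{1/2}\|g\|_2\|u\|_V$ for every $g\in H$. Put $u^{(0)}=f^{(0)}u$ and $u^{(s)}=(f^{(s)}-f^{(s-1)})u$. Since $\|fu\|_V\le\|u\|_V$, we obtain
\[
 \|u^{(0)}\|_V\le2\|u\|_V,\qquad \|u^{(s)}\|_V\le2W^{1/2-2^{s-1}}\|u\|_V\quad(s\ge1).
\]
Moreover, $fu=\sum_su^{(s)}$ uniformly in $t$, and $u^{(s)}$ has size at most $W^{C2^s}$. Applying the induction hypothesis to each $u^{(s)}$ and summing proves~\eqref{eq:word}.

The operator $\tau^{a_i\cdot t}f_i\tau^{-a_i\cdot t}$ is multiplication by $f_i(\cdot-a_i\cdot t)$. Hence, on constant polynomials, multiplication by $T_K(f_1,\dots,f_n)$ is a composition of the three operations. Apply it $j$ times to the constant $1$. Then~\eqref{eq:word} with $W=B$ bounds the $L^{2j}$ norm of $T_K(f_1,\dots,f_n)$.
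\end{proof}

\section{Estimates at a single scale}\label{sec:single}

We next show that, at one scale, an $L^2$ function with small Fourier coefficients makes a small contribution. Let $\alpha_0,\dots,\alpha_d\in\Z^m$ be square-independent, with $d\ge1$.

\begin{theorem}[Manners~\cite{Man}]\label{thm:Manners}
There are $C,c>0$ such that, for every sufficiently large prime $p$ and all functions $g_i$ on $\Z/p\Z$ bounded by one,
\[
 \Big|\mathop{\mathbb E}_{x\in\Z/p\Z,\ t\in(\Z/p\Z)^m}\prod_{i=0}^dg_i(x-\alpha_i\cdot t)\Big|
 \le C\min_i\|\wh g_i\|_\infty^c .
\]
Here the Fourier coefficients are defined using the uniform probability measure.
\end{theorem}

This is the case of true complexity one of the polynomial bound in~\cite{Man}, combined with $\|g\|_{U^2}^2\le\|\wh g\|_\infty$ for $|g|\le1$. The same inequality holds for
\[
 \Lambda(g_0,\dots,g_d)=\int_{\T^{1+m}}\prod_{i=0}^dg_i(x-\alpha_i\cdot t)\rd x\rd t .
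\]
Indeed, for trigonometric polynomials both sides coincide with their discrete versions when $p$ is large. The general case follows by taking Fej\'er means.

\begin{lemma}\label{lem:L2}
If $\|g_0\|_2,\|g_d\|_2\le1$ and $|g_i|\le1$ for $0<i<d$, then $|\Lambda(g_0,\dots,g_d)|\lesssim\|\wh g_0\|_\infty^c$.
\end{lemma}

\begin{proof}
Any two of the variables $x-\alpha_i\cdot t$ are independent and uniform on $\T$. Therefore
\begin{equation}\label{eq:twoL1}
 |\Lambda(g_0,\dots,g_d)|\le\|g_i\|_1\|g_j\|_1\prod_{l\ne i,j}\|g_l\|_\infty\qquad(i\ne j).
\end{equation}
If $\|g\|_2\le1$, the part of $g$ where $|g|>B$ has $L^1$ norm at most $1/B$. Truncating at height $B$ and optimizing in $B$, we see that it suffices to treat $|g_d|\le1$.

For $1\le i\le d$, let $\|g\|_{(i)}$ be the supremum of $|\Lambda|$ with $g$ in position $i$, with $\|g_0\|_2\le1$, and with the other functions bounded by one. This seminorm is at most $\|g\|_1$. Truncation of $g_0$ and Theorem~\ref{thm:Manners} give
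\begin{equation}\label{eq:semi}
 \|g\|_{(i)}\lesssim\|\wh g\|_\infty^c\qquad\text{for }|g|\le1 .
\end{equation}

We claim that, for $|g|\le1$ and $0<\delta<1$, there is $g'$ with $\|g-g'\|_{(i)}\le\delta$ and $\|\wh{g'}\|_{\ell^1}\le C\delta^{-C}$. Suppose that there is no such approximation with $\|\wh{g'}\|_{\ell^1}\le B$. The Hahn--Banach theorem gives a function $D$ with $|\langle\cdot,D\rangle|\le\|\cdot\|_{(i)}$, hence $|D|\le1$, such that
\[
 \delta+B\|\wh D\|_\infty\le|\langle g,D\rangle|\le\|D\|_2\le1 .
\]
By~\eqref{eq:semi}, $\delta^2\le\|D\|_2^2\le\|D\|_{(i)}\lesssim B^{-c}$. This proves the claim.

Replace $g_1,\dots,g_d$ in turn by such approximations $g_i'$, with $\|\wh{g_i'}\|_{\ell^1}\le B_i$ and $B_i\ge1$. At the $i$th step, use accuracy $\delta/(B_1\cdots B_{i-1})$. Each replacement changes $\Lambda$ by at most $\delta$. When the last $d$ inputs are characters, $\Lambda$ is either zero or a Fourier coefficient of $g_0$. Consequently,
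\[
 |\Lambda(g_0,\dots,g_d)|\le d\delta+C\delta^{-C}\|\wh g_0\|_\infty .
\]
Optimizing in $\delta$ finishes the proof.
\end{proof}

For a unit interval $I$, let $I^*$ be the concentric interval of length $P$. Here $P$ is a sufficiently large constant depending on the vectors.

\begin{lemma}\label{lem:single}
Let $h$ be supported in a unit interval $I$, with $\|h\|_2\le1$ and $|\int h(y)e(-\gamma y)\rd y|\le\lambda$ for all $\gamma\in\Z$. Let $|f_i|\le1$ for $0<i<d$, and put
\[
 \Phi(t)=\int h(y)\prod_{i=1}^df_i\big(y-(\alpha_i-\alpha_0)\cdot t\big)\rd y .
\]
For every piece $\psi$ at scale one, every cube $\Delta\subseteq[-2,2]^m$, and every $\zeta\in\R^m$,
\[
 \Big|\int_\Delta\Phi(t)e(\zeta\cdot t)\psi(t)\rd t\Big|\lesssim\lambda^c\|f_d\|_{L^2(I^*)} .
\]
\end{lemma}

\begin{proof}
Normalize $\|f_d\|_{L^2(I^*)}=1$. Restrict all the functions to $I^*$, extend them with period $P$, and integrate in $y$ over a period. This does not change $\Phi$ on $[-2,2]^m$, and it makes $\Phi$ periodic and bounded by one.

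The Fourier coefficients of $h$ on $I$ have $\ell^3$ norm at most $\lambda^{1/3}$. Those of any exponential on $I$ have bounded $\ell^{3/2}$ norm. So the coefficients of the $P$-periodic extension of $h$ are $O(\lambda^{1/3})$.

The frequencies of $\Phi$ have the form $P^{-1}\sum_i\xi_i(\alpha_i-\alpha_0)$ with $\xi_i\in\Z$. The corresponding character of $t$ can be absorbed by multiplying $h$ and the $f_i$ by characters. Lemma~\ref{lem:L2} therefore shows that all Fourier coefficients of $\Phi$ are $O(\lambda^c)$, whence $\|\wh\Phi\|_{\ell^3}\lesssim\lambda^{c/3}$. Finally, the coefficients of $\chi_\Delta(t)e(\zeta\cdot t)\psi(t)$ have bounded $\ell^{3/2}$ norm, and we apply Parseval's identity.
\end{proof}

\section{Construction of the projections}\label{sec:proj}

Here we approximate the operator at each scale by one that involves few frequencies on each interval.

Fix $\alpha_0,\dots,\alpha_d\in\Z^m$ and functions $f_1,\dots,f_{d-1}$ bounded by one. Put $b_j=\alpha_{j-1}-\alpha_j$, and choose $A\ge1$ with $|b_j\cdot t|\le A$ on $[-2,2]^m$. Let $r_1>\dots>r_{N+1}$ be powers of two, and let $K_k$ be a piece at scale $r_k$ for $k\le N$. Define
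\begin{align*}
 \cT_kg&=\int\tau^{b_d\cdot t}f_{d-1}\tau^{b_{d-1}\cdot t}\cdots f_1\tau^{b_1\cdot t}g\;K_k(t)\rd t\\
 &=\int g\big(\cdot-(\alpha_0-\alpha_d)\cdot t\big)\prod_{0<i<d}f_i\big(\cdot-(\alpha_i-\alpha_d)\cdot t\big)K_k(t)\rd t .
\end{align*}

Let $\cD_k$ be the set of dyadic intervals of length $r_k$. The functions $e_{I,\gamma}(y)=r_k^{-1/2}\chi_I(y)e(\gamma y)$, with $I\in\cD_k$ and $\gamma\in r_k^{-1}\Z$, form an orthonormal basis of $L^2(\R)$. A \emph{projection of level $k$ and rank at most $W$} is the orthogonal projection onto the span of a part of this basis containing at most $W$ functions for each $I$. Let $\tau_k^s$ denote cyclic translation by $s$ inside each $I\in\cD_k$. It commutes with every projection of level $k$.

Let $\|g_k\|_2\le1$ for $1\le k\le N$. We assume one of the following.
\begin{enumerate}
 \item[(A)] The list $\alpha_0,\dots,\alpha_d$ is square-independent.
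 \item[(B)] The list $\alpha_1,\dots,\alpha_d$ is square-independent, and each $g_k$ lies within $N^{-2}$ of the range of a projection of level $k$ and rank at most $N^{C_0}$.
\end{enumerate}
In case (B), constants may depend on $C_0$. This case is needed only for exponents outside the local $L^2$ range.

\begin{proposition}\label{prop:proj}
There are constants $C_1,C_2\ge3$ with the following property. If $r_k/r_{k+1}\ge N^{C_2}$ for all $k$, then there are projections $\Pi_{j,k}$ of level $k$ and rank at most $N^{C_1}$, for $1\le j\le d$ and $1\le k\le N+1$, such that
\begin{align}
 \|(1-\Pi_{j,l})\tau^s\Pi_{j,k}\|&\lesssim N^{-2}&&\text{if }k<l,\ |s|\le Ar_k,\label{eq:nest}\\
 \|(\tau^s-\tau_k^s)\Pi_{j,k}\|&\lesssim N^{-2}&&\text{if }k\le N,\ |s|\le Ar_{k+1}.\label{eq:comm}
\end{align}
Moreover, with $U_{j,k}(t)=\tau^{b_j\cdot t}\Pi_{j,k}$ and
\[
 \wt\cT_k=\int U_{d,k}(t)f_{d-1}U_{d-1,k}(t)\cdots f_1U_{1,k}(t)\,K_k(t)\rd t,
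\]
we have
\begin{equation}\label{eq:approx}
 \|\cT_kg_k-\wt\cT_kg_k\|_2\lesssim N^{-2}\qquad(1\le k\le N).
\end{equation}
\end{proposition}

\begin{proof}
Put $\epsilon=N^{-2}$ and $M=N^{C_2}$. The construction proceeds by induction on $j$. None of the ranks will depend on $M$, which is chosen last.

\smallskip
\emph{Step $1$. Inherited frequencies.}
In Step~2 we choose a set $\mathcal N_j(I)\subseteq|I|^{-1}\Z$ of at most $N^C$ new frequencies for each $I\in\cD_k$. For $k=N+1$ it is empty. Given these sets, put $\mathcal E_j(I)=\mathcal N_j(I)$ for $I\in\cD_1$, and
\[
 \mathcal E_j(I)=\mathcal N_j(I)\cup
 \bigcup_{I'\in\cD_{k-1},\ \operatorname{dist}(I,I')\le Ar_{k-1}}\mathcal E_j(I')
 \qquad(I\in\cD_k,\ k>1).
\]
The distances sum geometrically, so only $O(1)$ intervals of each earlier level contribute to $\mathcal E_j(I)$. Thus $\#\mathcal E_j(I)\le V$ for some $1\le V\le N^C$. Put $L=V\epsilon^{-2}$. Let $\Pi_{j,k}$ retain those $e_{I,\gamma}$ for which $\operatorname{dist}(\gamma,\mathcal E_j(I))\le L/r_k$. Its rank is at most $W=3LV$.

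\smallskip
\emph{Step $2$. New frequencies.}
Fix $k\le N$ and rescale so that $r_k=1$. Put $G_0=g_k$ and $G_j(t)=f_jU_{j,k}(t)G_{j-1}(t)$. Let $\|f_d\|_2\le1$. Inserting the projections one at a time, we find that $\int f_d(\cT_kg_k-\wt\cT_kg_k)$ is the sum over $1\le j\le d$ of
\begin{equation}\label{eq:error}
 \iint\big[(1-\Pi_{j,k})G_{j-1}(t)\big](y)\prod_{i=j}^df_i\big(y-(\alpha_i-\alpha_{j-1})\cdot t\big)K_k(t)\rd y\rd t .
\end{equation}
In case (B) with $j=1$, take the frequencies supplied by the hypothesis as the new ones. Then~\eqref{eq:error} is $O(\epsilon)$. In all other cases, $\alpha_{j-1},\dots,\alpha_d$ is square-independent and we argue as follows.

Fix $I\in\cD_k$ and put $\kappa_I=\|g_k\|_{L^2(I^*)}$. Expand the projections occurring in $G_{j-1}$, which have already been constructed, in their basis vectors. Note that
\[
 \tau^se_{I',\gamma}=e(-\gamma s)\,\chi_{I'+s}\,e(\gamma\,\cdot),
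 \qquad\|\chi_{I'+s}-\chi_{I'+s'}\|_2\lesssim|s-s'|^{1/2}.
\]
Only intervals inside $I^*$ contribute on $I$. For $t,t'\in[-2,2]^m$, we obtain
\begin{gather*}
 \chi_IG_{j-1}(t)=\sum_{\beta=1}^Ee(\zeta_\beta\cdot t)h_\beta(t),\\
 \|h_\beta(t)\|_2\le\kappa_I,\qquad\|h_\beta(t)-h_\beta(t')\|_2\lesssim|t-t'|^{1/2}\kappa_I .
\end{gather*}
Here $E\le N^C$ and each $h_\beta(t)$ is supported in $I$.

Partition $[-2,2]^m$ into cubes $\Delta$ of side $\delta=(\epsilon/E)^2$, with centers $t_\Delta$. Define $\lambda$ by $\lambda^c=\epsilon\delta^m/E$, where $c$ comes from Lemma~\ref{lem:single}. Let $\mathcal N_j(I)$ be the set of integers $\gamma$ such that
\[
 |\langle h_\beta(t_\Delta),e_{I,\gamma}\rangle|>\lambda\kappa_I\qquad\text{for some }\beta\text{ and }\Delta .
\]
By Bessel's inequality, it has $O(E\delta^{-m}\lambda^{-2})\le N^C$ elements.

On each $\Delta$, replace $h_\beta(t)$ by $h_\beta(t_\Delta)$. The function $(1-\Pi_{j,k})h_\beta(t_\Delta)$ has Fourier coefficients at most $\lambda\kappa_I$, so Lemma~\ref{lem:single} applies. The part of~\eqref{eq:error} with $y\in I$ is therefore
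\[
 \lesssim(E\delta^{1/2}+E\delta^{-m}\lambda^c)\,\kappa_I\|f_d\|_{L^2(I^*)}
 \lesssim\epsilon\,\kappa_I\|f_d\|_{L^2(I^*)} .
\]
Summing over $I$ by the Cauchy--Schwarz inequality proves~\eqref{eq:approx}.

\smallskip
\emph{Step $3$. Translations.}
Let $g$ be in the range of $\Pi_{j,k}$. For $I\in\cD_k$,
\begin{equation}\label{eq:sup}
 \|g\|_{L^\infty(I)}^2\le Wr_k^{-1}\|g\|_{L^2(I)}^2 .
\end{equation}
The functions $\tau^sg$ and $\tau_k^sg$ differ only within distance $|s|$ of the endpoints of these intervals. So the left side of~\eqref{eq:comm} is $O((W/M)^{1/2})$.

To prove~\eqref{eq:nest}, assign each retained frequency on $I$ to a nearest point of $\mathcal E_j(I)$. On $I$, this gives an orthogonal decomposition
\[
 g=\sum_{\eta\in\mathcal E_j(I)}g_\eta\,e(\eta\,\cdot),
 \qquad\|g_\eta'\|_{L^2(I)}\le2\pi Lr_k^{-1}\|g_\eta\|_{L^2(I)} .
\]
Suppose that $J\in\cD_l$ and $J-s\subseteq I$. Then $\mathcal E_j(I)\subseteq\mathcal E_j(J)$, and the Fourier series of an exponential gives $\|(1-\Pi_{j,l})\chi_Je(\eta\,\cdot)\|_2^2\lesssim|J|/L$. Compare $g_\eta$ with its mean on $J-s$. By Poincar\'e's inequality,
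\[
 \|(1-\Pi_{j,l})\tau^sg\|_{L^2(J)}^2
 \lesssim V\sum_\eta\Big(L^{-1}\|g_\eta\|_{L^2(J-s)}^2+r_l^2\|g_\eta'\|_{L^2(J-s)}^2\Big).
\]
For those $J$ for which $J-s$ meets two intervals of $\cD_k$, use~\eqref{eq:sup} instead. Altogether, the square of the left side of~\eqref{eq:nest} is
\[
 \lesssim V/L+VL^2/M^2+W/M .
\]
Both estimates follow once $C_2$ is large enough.
\end{proof}

\section{Summation over the scales}\label{sec:sum}

Keep the setting of Proposition~\ref{prop:proj}. We now estimate the sum of the projected operators, using only the bound on the ranks, \eqref{eq:nest}, and~\eqref{eq:comm}.

\begin{proposition}\label{prop:sum}
For all $\sigma_k\in\{-1,0,1\}$, we have $\big\|\sum_{k=1}^N\sigma_k\wt\cT_k\big\|_{L^2\to L^2}\lessapprox1$.
\end{proposition}

We absorb the numbers $\sigma_k$ into the pieces and define $\|\cdot\|_V$ using $K=\sum_kK_k$. Put $\Pi_{j,0}=0$ and $\cD_0=\{\R\}$. We write $X\approx Y$ when two numbers, vectors, or operators differ in norm by $\lessapprox N^{-2}$.

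\subsection{Increments of the projections}
Fix $j$, omit it from the notation, and set $Q^{k,l}=\Pi_l-\Pi_k$ for $0\le k<l\le N+1$. These operators are self-adjoint contractions. By~\eqref{eq:nest} with $s=0$ and its adjoint, both $\Pi_l\Pi_k$ and $\Pi_k\Pi_l$ are within $O(N^{-2})$ of $\Pi_k$. Hence $(Q^{k,l})^2$ is within $O(N^{-2})$ of $Q^{k,l}$. Filling in gaps and telescoping, we obtain
\begin{equation}\label{eq:Bessel}
 \sum_{(k,l]\in\mathcal J}\|Q^{k,l}g\|_2^2\lesssim\|g\|_2^2
\end{equation}
for every family $\mathcal J$ of disjoint intervals of indices.

By~\eqref{eq:comm} and its adjoint,
\begin{equation}\label{eq:commute}
 \tau^s\Pi_k\approx\tau_k^s\Pi_k\approx\Pi_k\tau^s\qquad(|s|\le Ar_{k+1}).
\end{equation}
Thus, for $Q=Q^{k,l}$ with $l\le N$ and $|s|\le Ar_{l+1}$,
\begin{equation}\label{eq:long}
 \tau^sQ\approx\tau_l^s\Pi_lQ\approx Q\tau_l^s\Pi_l\approx Q\tau_l^s\Pi_lQ .
\end{equation}
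We also need a version for larger translations:
\begin{equation}\label{eq:short}
 \tau^sQ^{k-1,k}\approx Q^{k-1,k+1}\tau^sQ^{k-1,k}\qquad(1\le k\le N,\ |s|\le Ar_k).
\end{equation}
Indeed, $\Pi_{k+1}\tau^sQ^{k-1,k}\approx\tau^sQ^{k-1,k}$ by~\eqref{eq:nest}, while $\Pi_{k-1}\tau^sQ^{k-1,k}\approx\tau^s\Pi_{k-1}Q^{k-1,k}\approx0$ by~\eqref{eq:commute}. From now on we restore the index and write $Q_j^{k,l}$.

\subsection{Local polynomials}
A \emph{polynomial of level $l$} is a polynomial $u$ with compactly supported coefficients in $L^2(\R)$ such that $\chi_Iu$ has at most $N^C$ frequencies for each $I\in\cD_l$. The constant $C$ will increase only a bounded number of times. Put
\[
 \|u\|_{(l)}^2=\sum_{I\in\cD_l}\|\chi_Iu\|_V^2 .
\]
A polynomial of level $k$ also has level $l$ for every $l\ge k$.

Apply Corollary~\ref{cor:shear} on each interval. If $u$ has level $l\ge1$ and $|f|\le1$, then $f\tau_l^{\pm b_j\cdot t}\Pi_{j,l}u(t)$ has level $l$, and
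\begin{equation}\label{eq:step}
 \|f\tau_l^{\pm b_j\cdot t}\Pi_{j,l}u\|_{(l)}\lessapprox\|u\|_{(l)} .
\end{equation}

Call a family $\mathcal J$ of index intervals \emph{thin} if it is a union of $O(\log N)$ disjoint families. If $u$ has level $k_0$ and $\mathcal J$ is thin, then
\begin{equation}\label{eq:refine}
 \sum_{(k,l]\in\mathcal J,\ k\ge k_0}\|Q_j^{k,l}u\|_{(l)}^2\lessapprox\|u\|_{(k_0)}^2 .
\end{equation}
To see this, note that these operators $Q_j^{k,l}$ preserve $L^2(I)$ for each $I\in\cD_{k_0}$. In particular, $Q_j^{k,l}u$ has level $k_0$. On each such $I$, apply Lemma~\ref{lem:RM} to the operators $\chi_JQ_j^{k,l}$ with $J\in\cD_l$, using~\eqref{eq:Bessel}.

For $l\ge1$, let $l^-$ be obtained by deleting the lowest nonzero binary digit of $l$. Put $\cC(k)=\{k,k^-,k^{--},\dots,0\}$. The intervals $(l^-,l]$ with $l\le N$ form a thin family, and $\#\cC(k)\lesssim\log N$. For $l\ge1$,
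\begin{equation}\label{eq:binary}
 l\in\cC(k)\quad\Longleftrightarrow\quad l\le k<2l-l^- .
\end{equation}

Fix compactly supported unit vectors $g,h\in L^2(\R)$. For $0\le k\le N$, define the partial products
\[
 X_{0,k}=g,\quad X_{j,k}=f_jU_{j,k}X_{j-1,k},\qquad
 Y_{d,k}=h,\quad Y_{j,k}=\overline{f_j}\,U_{j+1,k}^*Y_{j+1,k},
\]
where $1\le j<d$. These are functions of $t$ with values in the unit ball of $L^2$.

\begin{lemma}\label{lem:partial}
For $0\le j<d$ and $0\le l\le N$, there are polynomials $u_{j,l}$ of level $l$ with $u_{j,0}=X_{j,0}$ and
\[
 \sum_l\|u_{j,l}\|_{(l)}^2\lessapprox1,\qquad
 X_{j,l}-X_{j,l^-}\approx u_{j,l}\quad\text{for }l\ge1,\ |t|\le2r_{l+1}.
\]
The sums $\wt X_{j,k}=\sum_{l\in\cC(k)}u_{j,l}$ satisfy $\wt X_{j,k}\approx X_{j,k}$ for $|t|\le2r_{k+1}$. For every $i$ and every thin family $\mathcal J$,
\begin{equation}\label{eq:square}
 \sum_{(k,l]\in\mathcal J}\|Q_i^{k,l}\wt X_{j,k}\|_{(l)}^2\lessapprox1 .
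\end{equation}
The functions $Y_{j,k}$ have approximations $\wt Y_{j,k}$ with the same properties.
\end{lemma}

\begin{proof}
The approximation by $\wt X_{j,k}$ follows from the first assertion by telescoping. For~\eqref{eq:square}, use the Cauchy--Schwarz inequality over $\cC(k)$ and apply~\eqref{eq:refine} to each of the polynomials $u_{j,k_0}$.

We prove the first assertion by induction on $j$. For $j=0$, take $u_{0,0}=g$ and $u_{0,l}=0$ for $l\ge1$. Given the assertion for $j-1$, set
\begin{equation}\label{eq:w}
 w_{j,l}=u_{j-1,l}+Q_j^{l^-,l}\wt X_{j-1,l^-}\quad(l\ge1),
 \qquad\text{so that}\qquad\sum_l\|w_{j,l}\|_{(l)}^2\lessapprox1 .
\end{equation}
For $|t|\le2r_{l+1}$, formulas~\eqref{eq:commute} and~\eqref{eq:long} give
\begin{align*}
 X_{j,l}-X_{j,l^-}
 &=f_j\tau^{b_j\cdot t}\Big(\Pi_{j,l}(X_{j-1,l}-X_{j-1,l^-})+Q_j^{l^-,l}X_{j-1,l^-}\Big)\\
 &\approx f_j\tau_l^{b_j\cdot t}\Pi_{j,l}w_{j,l}.
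\end{align*}
Take the last expression as $u_{j,l}$, put $u_{j,0}=0$, and use~\eqref{eq:step}.

By~\eqref{eq:commute}, $U_{j,k}^*(t)\approx\tau^{-b_j\cdot t}\Pi_{j,k}$ for $|t|\le2r_{k+1}$. The same argument, with $j$ decreasing, therefore applies to $Y_{j,k}$.
\end{proof}

Note that~\eqref{eq:w} is also available for $j=d$.

\subsection{Completing the estimate}

\begin{proof}[Proof of Proposition~\ref{prop:sum}]
The quantity $\Phi_k(t)=\langle U_{j,k}X_{j-1,k},Y_{j,k}\rangle$ does not depend on $j$. We have $\Phi_0=0$ and $\langle\wt\cT_kg,h\rangle=\int\Phi_kK_k$. Changing the projections one at a time gives
\begin{equation}\label{eq:tele}
 \Phi_l-\Phi_k=\sum_{j=1}^d\big\langle\tau^{b_j\cdot t}Q_j^{k,l}X_{j-1,l},\,Y_{j,k}\big\rangle\qquad(k<l).
\end{equation}
By~\eqref{eq:binary}, applied to $k-1$,
\begin{equation}\label{eq:split}
 \sum_{k=1}^N\int\Phi_kK_k
 =\sum_{k=1}^N\int(\Phi_k-\Phi_{k-1})K_k+\sum_{l=1}^{N-1}\int(\Phi_l-\Phi_{l^-})K^{(l)},
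\end{equation}
where $K^{(l)}$ is the sum of $K_k$ over $l<k\le l^+:=\min(N,2l-l^-)$.

Consider the first sum, and let $|t|\le2r_k$. We have
\[
 \|X_{j,k}-X_{j,k-1}\|_2\le\|X_{j-1,k}-X_{j-1,k-1}\|_2+\|Q_j^{k-1,k}X_{j-1,k-1}\|_2 .
\]
Iteration yields $\|Q_j^{k-1,k}X_{j-1,k}\|_2\le\sum_{i\le j}\|Q_i^{k-1,k}X_{i-1,k-1}\|_2$. By~\eqref{eq:short}, \eqref{eq:tele}, and Lemma~\ref{lem:partial},
\[
 |\Phi_k-\Phi_{k-1}|\lessapprox N^{-2}
 +\sum_{i,j}\|Q_i^{k-1,k}\wt X_{i-1,k-1}\|_2\,\|Q_j^{k-1,k+1}\wt Y_{j,k-1}\|_2 .
\]
Integrate against $|K_k|\lesssim r_k^{-m}$, and apply~\eqref{eq:local} on each interval. The Cauchy--Schwarz inequality and~\eqref{eq:square} then show that the first sum in~\eqref{eq:split} is $\lessapprox1$.

For the second sum, let $\omega$ be smooth, equal to one for $|t|\le2$, and zero for $|t|\ge3$. Since consecutive scales differ by a factor of at least eight,
\[
 K^{(l)}(t)=\big(\omega(t/r_{l+1})-\omega(t/r_{l^++1})\big)K(t).
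\]
The factor in parentheses is a superposition of characters with total mass $O(1)$. Modulation invariance and~\eqref{eq:pair} therefore give
\begin{equation}\label{eq:pairl}
 \Big|\int\langle u,v\rangle K^{(l)}\Big|\lessapprox\|u\|_{(l)}\|v\|_{(l)}
\end{equation}
for polynomials $u,v$ of level $l$.

On the support of $K^{(l)}$ we have $|t|\le2r_{l+1}$. In~\eqref{eq:tele} with $k=l^-$, write $X_{j-1,l}$ as $(X_{j-1,l}-X_{j-1,l^-})+X_{j-1,l^-}$. Use the third expression in~\eqref{eq:long} on the first part and the fourth on the second. This gives
\[
 \Phi_l-\Phi_{l^-}\approx\sum_{j=1}^d\big\langle\tau_l^{b_j\cdot t}\Pi_{j,l}w_{j,l},\;Q_j^{l^-,l}\wt Y_{j,l^-}\big\rangle .
\]
The errors contribute $\lessapprox1$, since $\sum_l\|K^{(l)}\|_1\lesssim N^2$. By~\eqref{eq:pairl} and~\eqref{eq:step}, the main terms contribute
\[
 \lessapprox\sum_j\sum_l\|w_{j,l}\|_{(l)}\,\|Q_j^{l^-,l}\wt Y_{j,l^-}\|_{(l)} .
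\]
This is $\lessapprox1$ by~\eqref{eq:square}, \eqref{eq:w}, and the Cauchy--Schwarz inequality.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We first remove the projections and the separation of the scales. This gives the local $L^2$ range. The remaining exponents then come from an estimate for higher moments.

\begin{lemma}\label{lem:combined}
Let $r_1>\dots>r_N$ be arbitrary powers of two, and let $\cT_k$ and $g_k$ be as in Section~\ref{sec:proj}, satisfying \textup{(A)} or \textup{(B)}. Put $g_0=0$, and suppose that
\begin{equation}\label{eq:var}
 \sum_i\|g_{k_i}-g_{k_{i-1}}\|_2^2\le1\qquad\text{whenever }0=k_0<k_1<\cdots .
\end{equation}
Then $\|\sum_k\cT_kg_k\|_2\lessapprox1$.
\end{lemma}

\begin{proof}
Divide the scales into $O(\log N)$ classes, each separated as required in Proposition~\ref{prop:proj}. It suffices to treat one class, which we complete with zero pieces and zero functions at smaller scales. By~\eqref{eq:approx}, we may replace $\cT_k$ by $\wt\cT_k$.

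Let $B_l=\{k\le N:l\in\cC(k)\}$ for $l\ge1$. By~\eqref{eq:binary}, the sets $B_l$ with a fixed value of $l-l^-$ are disjoint. Averaging over signs in Proposition~\ref{prop:sum} gives
\[
 \sum_l\Big\|\sum_{k\in B_l}\wt\cT_k^*h\Big\|_2^2\lessapprox\|h\|_2^2 .
\]
Also $\sum_l\|g_l-g_{l^-}\|_2^2\lesssim\log N$ by~\eqref{eq:var}. It remains to apply the Cauchy--Schwarz inequality to
\[
 \sum_k\langle\wt\cT_kg_k,h\rangle=\sum_l\Big\langle g_l-g_{l^-},\sum_{k\in B_l}\wt\cT_k^*h\Big\rangle .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After a dilation in $x$, we may assume $a_i\in\Z^m$. Put $a_0=0$ and $p_0=p'$, and consider the form
\begin{equation}\label{eq:form}
 \iint\prod_{i=0}^nf_i(x-a_i\cdot t)K(t)\rd t\rd x .
\end{equation}
Adding a fixed vector to all the $a_i$ changes neither this form nor square independence. So all $n+1$ functions play the same role.

\smallskip
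\emph{Step $1$. The local $L^2$ range.}
Take any two of the functions in $L^2$ and the others in $L^\infty$. Order the vectors as $\alpha_0,\dots,\alpha_n$ so that these two functions come first and last. Lemma~\ref{lem:combined} in case (A), with $g_k$ equal to the first function for all $k\ge1$, shows that~\eqref{eq:form} has norm $\lessapprox1$. These choices of exponents are the vertices of the set
\[
 \Big\{0\le1/p_i\le1/2,\ \ \sum_{i=0}^n1/p_i=1\Big\}.
\]
Multilinear interpolation proves the second assertion of the theorem.

\smallskip
\emph{Step $2$. Higher moments.}
Suppose that all the scales are at most one, and that $f_1,\dots,f_n$ are bounded by one and supported in an interval of length $O(1)$. We claim that
\begin{equation}\label{eq:moments}
 \|T_K(f_1,\dots,f_n)\|_{2q}\lessapprox1\qquad(q=1,2,\dots),
\end{equation}
with constants depending on $q$. The case $q=1$ follows from Step~1. Assume the claim for some $q$ and all such kernels.

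Order the scales decreasingly. Put $F_k=T_{K_k}(f_1,\dots,f_n)$ and $S_k=F_1+\dots+F_k$, with $S_0=0$. By Khintchine's inequality and the induction hypothesis,
\[
 \Big\|\Big(\sum_B\Big|\sum_{k\in B}F_k\Big|^2\Big)^{1/2}\Big\|_{2q}\lessapprox1
\]
for every family of disjoint index sets $B$. Taking dyadic blocks, we deduce that $S^*=\max_k|S_k|$ satisfies $\|S^*\|_{2q}\lessapprox1$. Define
\[
 g_k=\sum_{i=0}^qS_k^iS_{k-1}^{q-i},\qquad\text{so that}\qquad S_N^{q+1}=\sum_kg_kF_k .
\]
We have $|g_k|\lesssim(S^*)^q$ and
\[
 |g_l-g_k|\lesssim(S^*)^{q-1}\big(|S_l-S_k|+|S_{l-1}-S_{k-1}|\big).
\]
By H\"older's inequality, \eqref{eq:var} holds after the $g_k$ are divided by $C(\log N)^C$.

We next verify the approximation required in (B). Each $F_l$ is bounded and is supported in an interval of length $O(1)$. On $I\in\cD_l$, remove from its Fourier series the $O(\lambda^{-2})$ terms whose coefficients exceed $\lambda$ in modulus, and call the remainder $\rho$. Then $\|\rho\|_{L^2(I)}^2=\int_I\overline\rho F_l$. By Lemma~\ref{lem:single} after rescaling, this is $O(\lambda^c|I|)$. Thus $F_l$ is within $O(\lambda^{c/2})$ in $L^2$ of a function that has $O(\lambda^{-2})$ terms, with bounded coefficients, on each $I\in\cD_l$.

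The function $g_k$ is a sum of $O(N^q)$ products of $q$ factors $F_l$ with $l\le k$. Approximate the factors in turn, choosing each accuracy in terms of the suprema of the earlier approximations. We obtain a function within $N^{-2}/2$ of $g_k$ in $L^2$, supported in an interval of length $O(1)$. On each $I\in\cD_k$, it is a combination of at most $N^C$ exponentials with bounded coefficients. Any exponential is within $O((|I|/L)^{1/2})$ in $L^2(I)$ of a sum of $L$ terms of its Fourier series on $I$. Taking $L$ to be a large power of $N$ gives the required projection.

Apply Lemma~\ref{lem:combined} in case (B) to the list $0,a_1,\dots,a_n,0$. For this list, $\cT_kg=gF_k$. We conclude that $\|S_N^{q+1}\|_2\lessapprox1$, which is~\eqref{eq:moments} for $q+1$.

\smallskip
\emph{Step $3$. The remaining exponents.}
Now let the scales be arbitrary. Let $|f_1|\le\chi_E$ with $|E|<\infty$, and let $|f_i|\le1$ for $i\ge2$. Since $a_1\ne0$, a piece at scale $r$ contributes at $x$ at most a constant times the average of $\chi_E$ on $[x-Cr,x+Cr]$.

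Let $\mathcal M$ be the Hardy--Littlewood maximal operator and put $\Omega=\{\mathcal M\chi_E>N^{-2}\}$. Then $|\Omega|\lesssim N^2|E|$. The weak type inequality for $\mathcal M$ also gives
\[
 \int_{\R\setminus\Omega}|T_K(f_1,\dots,f_n)|^{2q}
 \lesssim N^{2q}\int_{\R\setminus\Omega}(\mathcal M\chi_E)^{2q}
 \lesssim N^{2q}N^{-2(2q-1)}|E|\le|E| .
\]
Let $J$ be a dyadic Whitney interval of $\Omega$. On $J$, each scale larger than $|J|$ contributes $O(N^{-2})$. The other scales involve only the values of the functions on a bounded dilate of $J$, so~\eqref{eq:moments} applies after rescaling. Summing over $J$, we obtain
\[
 \|T_K(f_1,\dots,f_n)\|_{2q}\lessapprox N^{1/q}|E|^{1/(2q)} .
\]

Fix $2<p<\infty$ and take $q$ large. Marcinkiewicz interpolation in $f_1$ with Step~1 bounds $T_K$ from $L^p\times L^\infty\times\dots\times L^\infty$ to $L^p$, with norm $O(N^\varepsilon)$. By symmetry, \eqref{eq:form} has norm $O(N^\varepsilon)$ whenever two of the exponents are conjugate and finite and the others are infinite. The convex hull of the corresponding points $(1/p_0,\dots,1/p_n)$ is
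\[
 \Big\{0\le1/p_i<1,\ \ \sum_{i=0}^n1/p_i=1\Big\}.
\]
Multilinear interpolation now proves~\eqref{eq:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} N. J. Alves and L. Grafakos, \emph{The bilinear Hilbert transforms are not of restricted weak type $(1,1,1/2)$}, arXiv preprint, November 2026.

\bibitem{Bou} J. Bourgain, \emph{Pointwise ergodic theorems for arithmetic sets}, Publ. Math. IH\'ES \textbf{69} (1989), 5--45.

\bibitem{DPT} C. Demeter, M. Pramanik, and C. Thiele, \emph{Multilinear singular operators with fractional rank}, Pacific J. Math. \textbf{246} (2010), 293--324.

\bibitem{DTT} C. Demeter, T. Tao, and C. Thiele, \emph{Maximal multilinear operators}, Trans. Amer. Math. Soc. \textbf{360} (2008), 4989--5042.

\bibitem{DKT} P. Durcik, V. Kova\v c, and C. Thiele, \emph{Power-type cancellation for the simplex Hilbert transform}, J. Anal. Math. \textbf{139} (2019), 67--82.

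\bibitem{Gow} W. T. Gowers, \emph{Decompositions, approximate structure, transference, and the Hahn--Banach theorem}, Bull. Lond. Math. Soc. \textbf{42} (2010), 573--606.

\bibitem{GW} W. T. Gowers and J. Wolf, \emph{The true complexity of a system of linear equations}, Proc. Lond. Math. Soc. \textbf{100} (2010), 155--176.

\bibitem{Hu} B. Hu, \emph{Sparse domination and an extended $L^p$ range for the trilinear Hilbert transform}, arXiv:2610.39096.

\bibitem{KP} S. Kwapie\'n and A. Pe\l czy\'nski, \emph{The main triangle projection in matrix spaces and its applications}, Studia Math. \textbf{34} (1970), 43--68.

\bibitem{LT1} M. Lacey and C. Thiele, \emph{$L^p$ estimates on the bilinear Hilbert transform for $2<p<\infty$}, Ann. of Math. \textbf{146} (1997), 693--724.

\bibitem{LT2} M. Lacey and C. Thiele, \emph{On Calder\'on's conjecture}, Ann. of Math. \textbf{149} (1999), 475--496.

\bibitem{Man} F. Manners, \emph{True complexity and iterated Cauchy--Schwarz}, arXiv:2109.05731.

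\bibitem{MTT} C. Muscalu, T. Tao, and C. Thiele, \emph{Multi-linear operators given by singular multipliers}, J. Amer. Math. Soc. \textbf{15} (2002), 469--496.

\bibitem{OAI} OpenAI, \emph{An $L^3$ bound for the trilinear Hilbert transform}, preprint, October 2026, \url{https://github.com/openai/math}.

\bibitem{Tao} T. Tao, \emph{Cancellation for the multilinear Hilbert transform}, Collect. Math. \textbf{67} (2016), 191--206.

\bibitem{ZK} P. Zorin-Kranich, \emph{Cancellation for the simplex Hilbert transform}, Math. Res. Lett. \textbf{24} (2017), 581--592.

\end{thebibliography}

\end{document}
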